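\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[plain]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rd}[1]{\lfloor #1\rceil}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\adj}{adj}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{Irreducibility of Littlewood polynomials of all degrees}
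\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choose a polynomial $f$ of degree $n$ with independent uniform coefficients in $\{\pm1\}$. We show by an elementary argument that $f$, with its cyclotomic factors removed, is irreducible except with probability
\[
O\bigl(\exp\bigl(-cn(\log\log n/\log n)^3\bigr)\bigr).
\]
This gives an asymptotic formula for the probability that $f$ is reducible whenever $n+1$ is composite. The bound holds for every nondegenerate finitely supported law of the coefficients, and in that generality the logarithms can be dropped if and only if Lehmer's conjecture is true. For the nonreciprocal part of $f$ we obtain an exponential bound unconditionally.
\end{abstract}

\maketitle

\section{Introduction}

A Littlewood polynomial is a polynomial all of whose coefficients are $\pm1$. Pick one, $f$, uniformly among the $2^{n+1}$ of degree $n$. In analogy with a conjecture of Odlyzko and Poonen \cite{OP} on $0,1$-polynomials, it has long been expected that
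\begin{equation}\label{eq:con}
\lim_{n\to\infty}\PP(f\text{ is reducible})=0.
\end{equation}
Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK} showed that this probability stays away from $1$. Bary-Soroker, Hokken, Kozma and Poonen \cite{BHKP} bounded it by $n^{-c}$ when $n+1$ is a power of $2$, or of a prime $p\ge7$ for which $2$ generates $(\Z/p^2\Z)^\times$. Assuming the Riemann hypothesis for Dedekind zeta functions, Breuillard and Varj\'u \cite[Theorem~2]{BV} proved that the noncyclotomic part of $f$ is irreducible outside an event of probability $\exp(-c\sqrt n/\log n)$. For \eqref{eq:con} alone they need only a zero-free disc around $1$ \cite[Theorem~5]{BV}, so \eqref{eq:con} follows from the zero-free half-plane recently announced by Cureton and Thorner \cite{CT}; the full hypothesis has been announced as well (see \cite{ERH}). For $0,1$-polynomials, Kogler \cite{Kogler} gave an elementary proof of the Odlyzko--Poonen conjecture, in which the exceptional event has probability $O(\exp(-cn/(\log n)^4))$.

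In this paper we prove, with no input from zeta functions, an error bound that is smaller than both of these and that holds for general coefficients. For Littlewood polynomials it has the following consequence.

\begin{theorem}\label{thm:short}
Let $f$ be a uniformly random Littlewood polynomial of degree $n\ge3$. If $N=n+1$ is composite, with least prime factor $p$, then
\begin{equation}\label{eq:asymp}
\PP(f\textnormal{ is reducible})=\bigl(1+O(n^{-1/6})\bigr)\,2^{-n}\sum_{k=0}^{N/p}\binom{N/p}{k}^{p}.
\end{equation}
If $N$ is prime, then $\PP(f\textnormal{ is reducible})\ll\exp(-cn(\log\log n/\log n)^3)$. The constant $c>0$ and the implied constants are absolute.
\end{theorem}

In particular, the probability in \eqref{eq:con} is asymptotic to $\sqrt{8/(\pi n)}$ for odd $n$, and is $O(1/n)$ for even $n$. When $p$ is close to $\sqrt n$, the right side of \eqref{eq:asymp} is smaller than the error term of \cite{BV}.

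To state the general result, we need some notation. For a nonzero polynomial $A$, let $A^*=X^{\deg A}A(1/X)$, and call $A$ \emph{reciprocal} if $A^*=\pm A$. An \emph{irreducible factor} is a nonconstant irreducible element of $\Z[X]$, taken up to sign. Let $M(A)$ be the Mahler measure of $A$, that is, the absolute value of its leading coefficient times $\prod_{A(\alpha)=0}\max(1,|\alpha|)$. Let $\lambda_n$ be the least value of $\log M(A)$ over the noncyclotomic irreducible $A\ne\pm X$ of degree between $1$ and $n$. Lehmer's conjecture says that $\inf_n\lambda_n>0$. We use two classical results. Dobrowolski \cite{Dob} proved that
\begin{equation}\label{eq:dob}
\lambda_n\gg(\log\log n/\log n)^3\qquad(n\ge3),
\end{equation}
and Smyth \cite{Smyth} proved that $M(A)>1.3$ for every nonreciprocal irreducible $A\neq\pm X$. We call $f$ \emph{almost irreducible} if it is a (possibly empty) product of cyclotomic polynomials times one nonreciprocal polynomial that is irreducible over $\Q$.

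\begin{theorem}\label{thm:main}
Let $H\ge1$, and let $\mu$ be a probability measure on $\Z\cap[-H,H]$ that is not a point mass. There exist $c,C>0$, depending only on $\mu$ and $H$, with the following property. Let $f=\sum_{i=0}^na_iX^i$, where $a_0,a_n\in[-H,H]$ are fixed nonzero integers and $a_1,\dots,a_{n-1}$ are independent with law $\mu$. Then:
\begin{itemize}
\item[(i)] With probability at least $1-Ce^{-cn}$, the polynomial $f$ has exactly one nonreciprocal irreducible factor, counted with multiplicity.
\item[(ii)] For $0<\lambda\le1$, the probability that $f$ and $f^*$ have a common irreducible factor $A$ with $\log M(A)\ge\lambda$ is at most $Cne^{-c\lambda n}$.
\item[(iii)] With probability at least $1-Ce^{-c\lambda_nn}$, the polynomial $f$ is almost irreducible.
\end{itemize}
\end{theorem}

One would like to have $e^{-cn}$ in (iii) too. Breuillard and Varj\'u \cite[\S1.2]{BV} observed that such a bound would imply Lehmer's conjecture. Theorem~\ref{thm:main} shows that this is the only obstacle, and in the degrees studied in \cite{BHKP} it can be overcome.

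\begin{theorem}\label{thm:exp}\hfill
\begin{itemize}
\item[(i)] The factor $\lambda_n$ can be omitted from Theorem~\ref{thm:main}\textup{(iii)}, for all $\mu$ and $H$, if and only if Lehmer's conjecture is true.
\item[(ii)] Let $n+1$ be a power of a prime $p$. Then a uniformly random Littlewood polynomial of degree $n$ is almost irreducible with probability at least $1-Ce^{-cn}$, where $c,C>0$ depend only on $p$. They are absolute if $p=2$ or if $2$ generates $(\Z/p^2\Z)^\times$.
\end{itemize}
\end{theorem}

\begin{remark}
The bound in Theorem~\ref{thm:main}(i) is optimal up to the value of $c$: consider the Littlewood polynomials $(1+X-X^2)B(X^3)$ with $B$ a nonreciprocal Littlewood polynomial. For Littlewood polynomials of arbitrary degree, we do not obtain the bound $e^{-cn}$ in (iii) without Lehmer's conjecture. Nor do we obtain an asymptotic formula in Theorem~\ref{thm:short} when $N$ is prime.
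\end{remark}

\begin{remark}
The starting point for Theorem~\ref{thm:main}(i) is that a factorization $f=AB$ produces a second polynomial $g=A^*B$ with $gg^*=ff^*$. This device is due to Ljunggren \cite{Lj}, was developed by Filaseta \cite{Fil}, and was applied to random polynomials by Kogler \cite{Kogler}, who calls $g$ a twin of $f$. His argument uses that a twin of a $0,1$-polynomial is again a $0,1$-polynomial, and proceeds modulo $2$ and $4$; he mentions other laws as a subject for future work. In general we know only the Euclidean norm of $g$. We show in \S\ref{sec:ends} that the outer coefficients of $f$ nevertheless leave few possibilities for those of $g$, and in \S\ref{sec:nonrec} that the outer coefficients of both leave few possibilities for the rest of $f$.
\end{remark}

\begin{remark}
Until \S\ref{sec:final}, $f$ is as in Theorem~\ref{thm:main}, and constants may depend on $\mu$ and $H$. We assume throughout that $n$ is large, as we may after increasing $C$ and the implied constants. We put $\nu=\max_a\mu(a)<1$. We write $u[k]$ for the coefficient of $X^k$ in $u$. For polynomials and tuples of polynomials, $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ are the Euclidean norm and inner product of the coefficient vectors.
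\end{remark}

\section{Proof of Theorem~\ref{thm:main}(ii)}\label{sec:rec}

As in \cite[Proposition~3.2]{Kogler}, we condition on $f+f^*$, which leaves at most $n$ candidates for the common factor. To treat one candidate, we use an entropy estimate in place of the separation argument used there. A related lower bound for entropy in terms of Mahler measure appears in \cite{BVent}.

\begin{lemma}\label{lem:entropy}
Let $S\subset\{\pm1\}^m$ be nonempty, and let $V\subset\R^m$ be spanned by the differences of elements of $S$. Let $M\ge1$ and $I\subset\{1,\dots,m\}$. Suppose that $\|v\|^2\ge Mv_k^2$ whenever $k\in I$, $v\in V$ and $v_1=\dots=v_{k-1}=0$. Then
\[
\#S\le2^m\exp\bigl(-\tfrac12(1-1/M)\,\#I\bigr).
\]
\end{lemma}

\begin{proof}
Let $\xi$ be uniform on $S$, and put $\sigma_k=\EE\Var(\xi_k\mid\xi_1,\dots,\xi_{k-1})\in[0,1]$. Let $V_k=\{v\in V:v_1=\dots=v_{k-1}=0\}$. If $V_k=V_{k+1}$, then $\sigma_k=0$. Otherwise, let $w_k\in V_k$ be orthogonal to $V_{k+1}$ with $k$th coordinate $1$. Then $\|w_k\|^2\ge1$, and $\|w_k\|^2\ge M$ if $k\in I$. For $v\in V_k$ we have $\ip{v}{w_k}=v_k\|w_k\|^2$. So given $\xi_1,\dots,\xi_{k-1}$, the variable $\ip{\xi}{w_k}$ equals $\xi_k\|w_k\|^2$ plus a constant, and hence $\EE\ip{\xi}{w_k}^2\ge\|w_k\|^4\sigma_k$. The $w_k$ are pairwise orthogonal, so Bessel's inequality gives
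\[
m=\EE\|\xi\|^2\ge\sum_{k=1}^m\sigma_k+(M-1)\sum_{k\in I}\sigma_k.
\]
Thus $D=\sum_{k=1}^m(1-\sigma_k)$ satisfies $D\ge(M-1)(\#I-D)$, that is, $D\ge(1-1/M)\#I$. A random sign with mean $x$ has variance $1-x^2$ and entropy at most $\log2-x^2/2$. By the chain rule for entropy, $\log\#S\le m\log2-D/2$.
\end{proof}

\begin{lemma}\label{lem:signs}
Let $0<\lambda\le1$, and let $A\in\Z[X]$ be nonconstant and irreducible, with $A(0)\ne0$ and $\log M(A)\ge\lambda$. Let $J\subset\Z\cap[1,n/2)$, $P\in\Q[X]$ and $q\in\Q^\times$. If $(\xi_i)_{i\in J}$ are independent uniform signs, then
\[
\PP\Bigl(A\text{ divides }P+q\sum_{i\in J}\xi_i(X^i-X^{n-i})\text{ in }\Q[X]\Bigr)\le e^{2-\lambda\#J/4}.
\]
\end{lemma}

\begin{proof}
Let $S$ be the set of $\xi$ in this event, which we may assume nonempty, and let $V\subset\R^J$ be spanned by its differences. For $v\in V$, the polynomial $P_v=\sum_{i\in J}v_i(X^i-X^{n-i})$ is divisible by $A$. If $\xi\ne\xi'$ lie in $S$ and $v=(\xi-\xi')/2$, then $P_v\in\Z[X]$ has lowest nonzero coefficient $\pm1$, so $|A(0)|=1$ by Gauss's lemma. The bound is clear if $\#S=1$, so assume that $|A(0)|=1$.

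Put $M=M(A)>1$, and let
\[
b(z)=\prod_{A(\alpha)=0,\ |\alpha|<1}\frac{z-\alpha}{1-\bar\alpha z},\qquad b(z)^2=\sum_{d\ge0}\beta_dz^d.
\]
Then $b$ has real Taylor coefficients, $|b|=1$ on the unit circle, and $|b(0)|=1/M$. Suppose that $v\in V$, $k\in J$, and $v_i=0$ for $i<k$. Put $d=n-2k$ and $R=X^{-k}P_v$. Then $R(0)=v_k$ and $\|R\|^2=2\|v\|^2$. The function $R/b$ is holomorphic on the closed unit disc, so in $L^2$ of the circle we have $\ip{R}{b}=v_k/b(0)$. The unitary involution $\phi(z)\mapsto z^d\phi(1/z)$ sends $R$ to $-R$, and sends $b$ to a function $\tilde b$ with $\ip{b}{\tilde b}=\beta_d$. Therefore
\[
4M^2v_k^2=\ip{R}{b-\tilde b}^2\le2\|v\|^2(2-2\beta_d).
\]
If $|\beta_d|\le M-1$, this gives $\|v\|^2\ge Mv_k^2$. Since $\sum_{d\ge1}\beta_d^2=1-M^{-4}\le4(M-1)$, the inequality $|\beta_{n-2k}|\le M-1$ holds for all but at most $4/(M-1)$ of the $k\in J$. By Lemma~\ref{lem:entropy},
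\[
2^{-\#J}\#S\le\exp\bigl(2/M-\tfrac12(1-1/M)\#J\bigr).
\]
Finally, $1-1/M\ge1-e^{-\lambda}\ge\lambda/2$.
\end{proof}

Fix distinct $s,t$ in the support of $\mu$, and put $\kappa=2\mu(s)\mu(t)$. For an integer $K$ with $1\le K<n/2$, let
\[
J_K=\bigl\{i\in\Z\cap[K,n/2):\{a_i,a_{n-i}\}=\{s,t\}\bigr\}.
\]
Let $\mc F_K$ be the $\sigma$-algebra generated by $J_K$ and by the $a_i$ with $i\notin J_K$ and $n-i\notin J_K$. Given $\mc F_K$, the polynomial $f$ has the form considered in Lemma~\ref{lem:signs}, with $J=J_K$ and $q=(s-t)/2$, and $f+f^*$ is fixed. Moreover, $\#J_K$ is binomial with at least $(n-2K)/2$ trials and success probability $\kappa$, so for $0<\lambda\le1$,
\begin{equation}\label{eq:binom}
\EE\,e^{-\lambda\#J_K/4}\le e^{-\kappa\lambda(n-2K)/16}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
We have
\begin{equation}\label{eq:palin}
\PP(f^*=\pm f)\le2\nu^{\lfloor(n-1)/2\rfloor}.
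\end{equation}
Condition on $\mc F_1$, and suppose that $f+f^*\ne0$. Any common irreducible factor $A$ of $f$ and $f^*$ has $A(0)\neq0$ and is one of the at most $n$ irreducible factors of $f+f^*$. Apply Lemma~\ref{lem:signs} to each candidate with $\log M(A)\ge\lambda$, and average using \eqref{eq:binom}.
\end{proof}

We will need one more consequence of Lemma~\ref{lem:signs}. By the \emph{$K$-ends} of a polynomial $g$ of degree $n$ we mean the pair $(g,g^*)\bmod X^K$.

\begin{lemma}\label{lem:middle}
Let $1\le K<n/2$, and let $A$ be a nonreciprocal irreducible polynomial. Given the $K$-ends of $f$, the probability that $A$ divides $f$ is $O(e^{-c_1(n-2K)})$, where $c_1>0$ depends only on $\mu$.
\end{lemma}

\begin{proof}
We may assume that $A(0)\ne0$. The $K$-ends of $f$ are $\mc F_K$-measurable and independent of $J_K$. Apply Lemma~\ref{lem:signs} and \eqref{eq:binom} with $\lambda=\log1.3$, which Smyth's theorem permits.
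\end{proof}

\section{Minimal relations and the ends of a twin}\label{sec:ends}

A \emph{twin} of $f$ is a polynomial $g\in\Z[X]$ of degree $n$ with $gg^*=ff^*$. Comparing the coefficients of $X^n$ and of $X^0$ shows that
\begin{equation}\label{eq:twin}
\|g\|=\|f\|\le H\sqrt{n+1},\qquad 1\le|g[0]|\le H^2,\qquad 1\le|g^*[0]|\le H^2.
\end{equation}
The aim of this section is Lemma~\ref{lem:ends}, which bounds the number of possible $K$-ends of $g$, given those of $f$. We will recover the coefficients of $g$ one at a time from an integer vector of small norm, which we call a \emph{record}.

For every $s>0$, the number of $v\in\Z^m$ with $\|v\|^2\le Z$ is at most
\[
e^{sZ}\Bigl(\sum_{t\in\Z}e^{-st^2}\Bigr)^m\le e^{sZ}\bigl(1+\sqrt{\pi/s}\bigr)^m.
\]
Taking $s=\gamma\in(0,1/2)$, or letting $s\to\infty$ slowly, we see that this number is at most
\begin{equation}\label{eq:count}
\begin{cases}
\exp\bigl(O(\gamma\log(1/\gamma)\,n)\bigr)&\text{if }m\ll\gamma n\text{ and }Z\ll n,\\
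e^{o(n)}&\text{if }m\ll n\text{ and }Z=o(n).
\end{cases}
\end{equation}
Write $\rd{x}=\lfloor x+1/2\rfloor$. Then $|\rd x|\le2|x|$. Also, if $\rd x=\rd y$ and $x-y\in\Z$, then $x=y$.

\begin{definition}
Let $r\ge2$ and $j\ge1$, and let $u_1,\dots,u_r\in\R[X]$ have nonzero constant terms. A \emph{relation of order $j$} for $(u_1,\dots,u_r)$ is a tuple $x=(x_1,\dots,x_r)$ of real polynomials of degree less than $j$ with $\sum_ix_iu_i\equiv0\pmod{X^j}$. Among the relations with $x_1[0]=1$ there is a unique one of least norm. We call it the \emph{minimal relation} and denote its norm by $\rho_j(u_1,\dots,u_r)$.
\end{definition}

The minimal relation depends only on the $u_i$ modulo $X^j$. Truncating a relation gives a relation of lower order, so $\rho_j$ is nondecreasing in $j$. The next two lemmas are in the spirit of the Schur and Levinson recursions of linear prediction.

\begin{lemma}\label{lem:flat}
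Let $w$ be the minimal relation of order $j$ for $(u_1,\dots,u_r)$, and let $\rho=\|w\|$. For $y\in\R[X]^r$ and $k\ge0$, put $\eta_k(y)=\ip{y}{X^kw}/\rho^2$.
\begin{itemize}
\item[(i)] If $X^k$ divides each $y_i$ and $\sum_iy_iu_i\equiv0\pmod{X^{k+j}}$, then $\eta_k(y)=y_1[k]$.
\item[(ii)] We have $\sum_i|w_i(z)|^2=\rho^2$ whenever $|z|=1$.
\item[(iii)] For every $y$, we have $\sum_{k\ge0}\eta_k(y)^2\le\|y\|^2/\rho^2$.
\end{itemize}
\end{lemma}

\begin{proof}
By minimality, $w$ is orthogonal to all relations $x$ with $x_1[0]=0$. Hence $\ip{x}{w}=\rho^2x_1[0]$ for every relation $x$ of order $j$. Taking for $x$ the truncation of $X^{-k}y$ modulo $X^j$ proves (i). Taking for $x$ the truncation of $X^kw$ shows that $\ip{X^kw}{w}=0$ for $k\ge1$. So all nonconstant Fourier coefficients of $\sum_i|w_i|^2$ vanish, which proves (ii). It also follows that the tuples $X^kw/\rho$ are orthonormal, and (iii) is Bessel's inequality.
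\end{proof}

For $k\ge1$, let $(x,y)$ be the minimal relation of order $k$ for a pair $(u,v)$, and define $\Delta_k(u,v)=(xu+yv)[k]$. Since $x[0]=1$ and $y[0]=-u[0]/v[0]$, we have
\begin{equation}\label{eq:Delta}
\Delta_k(u,v)=u[k]-\frac{u[0]}{v[0]}\,v[k]+\bigl(\text{a function of }(u,v)\bmod X^k\bigr).
\end{equation}

\begin{lemma}\label{lem:growth}
For all $j\ge1$, we have $\sum_{1\le k<j}\Delta_k(u,v)^2\le\frac12v[0]^2\rho_j(u,v)^4$.
\end{lemma}

\begin{proof}
Let $w=(x,y)$ and $w'=(x',y')$ be the minimal relations of orders $k$ and $k+1$, with norms $\rho_k$ and $\rho_{k+1}$. By Lemma~\ref{lem:flat}(i), $\ip{w'}{w}=\rho_k^2$, so $\|w'-w\|^2=\rho_{k+1}^2-\rho_k^2$. We have
\[
(x'y-xy')v=x'(xu+yv)-x(x'u+y'v)\equiv\Delta_kX^k\pmod{X^{k+1}}.
\]
Thus $\Delta_k/v[0]$ is the coefficient of $X^k$ in $x'y-xy'=(x'-x)y-(y'-y)x$. By the Cauchy--Schwarz inequality,
\[
\Delta_k^2/v[0]^2\le\rho_k^2(\rho_{k+1}^2-\rho_k^2)\le\tfrac12(\rho_{k+1}^4-\rho_k^4).
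\]
Now sum over $k$.
\end{proof}

\begin{definition}
Fix $\epsilon\in(0,1/10)$, and put $j=\lfloor\epsilon n\rfloor$ and $T=n^{1/13}$. Call $f$ \emph{regular} if $\rho_{2j}(g^*,g)\ge T$ for every twin $g$ of $f$.
\end{definition}

\begin{lemma}\label{lem:regular}
The probability that $f$ is not regular is $O(e^{-cn})$, where $c>0$ and the implied constant may depend on $\epsilon$.
\end{lemma}

\begin{proof}
If $f$ is not regular, then it has a twin $g$ with
\begin{equation}\label{eq:irregular}
\rho_{2j}(g^*,g)<T.
\end{equation}
At least one of the following three cases occurs, and we bound the probability of each.

\smallskip\noindent
\emph{Case 1: $\rho_j(f,g^*,g)<T$ and $\rho_j(f^*,g^*,g)<T$.}
The minimal relations of order $j$ give congruences
\[
ug^*+vg\equiv0,\qquad xf+yg^*+zg\equiv0,\qquad x'f^*+y'g^*+z'g\equiv0\pmod{X^j},
\]
in which $u[0]=x[0]=x'[0]=1$ and each tuple of multipliers has norm less than $T$. Put $s=zu-yv$ and $s'=z'u-y'v$. Eliminating $g^*$ gives $uxf+sg\equiv0$ and $ux'f^*+s'g\equiv0$. Eliminating $g$ and cancelling the unit $u$ gives
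\[
s'xf-sx'f^*\equiv0\pmod{X^j}.
\]
Here $|s'[0]|=|a_n/g[0]|\ge H^{-2}$, and $|s|,|s'|\le T^2$ on the unit circle by Lemma~\ref{lem:flat}(ii). Truncating $(s'x,-sx')/s'[0]$, we conclude that
\begin{equation}\label{eq:smallrho}
\rho_j(f,f^*)\le\sqrt2H^2T^3\ll n^{3/13}.
\end{equation}

On the other hand, let $1\le k<j$, and condition on $(f,f^*)\bmod X^k$ and on $a_{n-k}$. By \eqref{eq:Delta}, at most one value of $a_k$ gives $|\Delta_k(f,f^*)|<1/2$. So the number of $k$ with $|\Delta_k(f,f^*)|\ge1/2$ stochastically dominates a binomial variable with $j-1$ trials and success probability $1-\nu$. Outside an event of probability $O(e^{-cn})$, this number is $\gg\epsilon n$. Then Lemma~\ref{lem:growth} gives $\rho_j(f,f^*)\gg(\epsilon n)^{1/4}$, which contradicts \eqref{eq:smallrho} for large $n$.

\smallskip\noindent
\emph{Case 2: $\rho_j(f^*,g^*,g)\ge T$.}
Condition on $f\bmod X^j$ and $f^*\bmod X^{3j}$. Define $\eta_k$ using the minimal relation of order $j$ for $(f^*,g^*,g)$. The record of $(f,g)$ consists of $g[0]$, $g^*[0]$ and the integers
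\[
\rd{g[0]\Delta_k(g^*,g)}\quad(1\le k<2j),\qquad\rd{\eta_k(f,-g,-g^*)}\quad(j\le k<2j).
\]
By Lemmas~\ref{lem:growth} and~\ref{lem:flat}(iii), together with \eqref{eq:twin} and \eqref{eq:irregular}, its squared norm is $O(T^4+n/T^2)=o(n)$. By \eqref{eq:count}, there are $e^{o(n)}$ possible records.

We claim that the record determines $(f,g,g^*)\bmod X^{2j}$. Suppose that $(f,g)$ and $(f_1,g_1)$ are compatible with the conditioning and have the same record. The triples $(f,g,g^*)$ and $(f_1,g_1,g_1^*)$ agree modulo $X$. Assume that they agree modulo $X^k$, where $1\le k<2j$. We first show that $f[k]=f_1[k]$. For $k<j$, this is part of the conditioning. For $k\ge j$, both pairs define the same functional $\eta_k$. Since $k+j\le\min(2k,3j)$, subtracting $ff^*=gg^*$ from $f_1f_1^*=g_1g_1^*$ gives
\[
(f_1-f)f^*-(g_1-g)g^*-(g_1^*-g^*)g\equiv0\pmod{X^{k+j}}.
\]
By Lemma~\ref{lem:flat}(i),
\[
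\eta_k(f_1,-g_1,-g_1^*)-\eta_k(f,-g,-g^*)=f_1[k]-f[k].
\]
This is an integer, and it vanishes because the records agree.

Next, the coefficient of $X^k$ in $gg^*=ff^*$ shows that $g[0]g^*[k]+g^*[0]g[k]$ is the same for both pairs. By \eqref{eq:Delta} and the equality of the records, so is the integer $g[0]g^*[k]-g^*[0]g[k]$. Hence $g[k]=g_1[k]$ and $g^*[k]=g_1^*[k]$, and the claim follows by induction.

So in Case 2 there are $e^{o(n)}$ possibilities for $(a_j,\dots,a_{2j-1})$. As $5j<n$, each has conditional probability at most $\nu^j$.

\smallskip\noindent
\emph{Case 3: $\rho_j(f,g^*,g)\ge T$.}
This is Case 2 for $f^*$, which has the same twins as $f$ and also satisfies the hypotheses of Theorem~\ref{thm:main}.
\end{proof}

\begin{lemma}\label{lem:ends}
Let $1\le K\le n$. As $f$ ranges over the regular polynomials with given $K$-ends and $g$ ranges over their twins, the $K$-ends of $g$ take at most $\exp(C_1\epsilon\log(1/\epsilon)n)$ values, provided that $n$ is large in terms of $\epsilon$. Here $C_1$ depends only on $H$.
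\end{lemma}

\begin{proof}
Now define $\eta_k$ using the minimal relation of order $2j$ for $(g^*,g)$. The record of $g$ consists of two parts. The first lists $g[k]$ and $g^*[k]$ for $k<2j$ and for $K-2j<k<K$; it has at most $8j$ entries and squared norm $O(n)$. The second lists $\rd{\eta_k(g,g^*)}$ for $2j\le k\le K-2j$; its squared norm is $O(n/T^2)=o(n)$, by regularity and Lemma~\ref{lem:flat}(iii). By \eqref{eq:count}, the number of records satisfies the stated bound.

Suppose that $g$ and $g_1$ have the same record. They define the same functionals $\eta_k$, and $gg^*\equiv g_1g_1^*\pmod{X^K}$. Assume that $(g,g^*)\equiv(g_1,g_1^*)\pmod{X^k}$, where $2j\le k\le K-2j$. Then
\[
(g_1-g)g^*+(g_1^*-g^*)g\equiv0\pmod{X^{k+2j}}.
\]
Lemma~\ref{lem:flat}(i) gives $\eta_k(g_1,g_1^*)-\eta_k(g,g^*)=g_1[k]-g[k]$, and this integer vanishes because the records agree. The coefficient of $X^k$ in the last congruence then gives $g_1^*[k]=g^*[k]$. By induction, and by the first part of the record, $g$ and $g_1$ have the same $K$-ends.
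\end{proof}

\section{Proof of Theorem~\ref{thm:main}(i) and (iii)}\label{sec:nonrec}

Fix a small $\delta\in(0,1/25)$, and put $K=\lceil(1-\delta)n/2\rceil$ and $L=n-2K$, so that $\delta n-2<L\le\delta n$. For a polynomial $u$ of degree at most $L$, write $\tilde u=X^Lu(1/X)$. Two polynomials of degree $n$ with the same $K$-ends differ by $X^Ku$ for such a $u$, and $(f+X^Ku)^*=f^*+X^K\tilde u$.

Let $\mc H$ be the set of pairs $(u,v)$ of integer polynomials of degree at most $L$ and norm at most $2H\sqrt{n+1}$. By \eqref{eq:count}, $\#\mc H\le\exp(O(\delta\log(1/\delta)n))$.

\begin{definition}\label{def:special}
Call $f$ \emph{special} if there are a twin $g$ of $f$ and pairs $(u_1,v_1),(u_2,v_2)\in\mc H$ such that
\begin{itemize}
\item[(a)] $u_1\tilde u_1\ne v_1\tilde v_1$;
\item[(b)] the two vectors $(\tilde u_i,u_i,\tilde v_i,v_i)$ are linearly independent over $\Q(X)$;
\item[(c)] $\tilde u_if+u_if^*\equiv\tilde v_ig+v_ig^*\pmod{X^K}$ for $i=1,2$.
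\end{itemize}
\end{definition}

\begin{lemma}\label{lem:special}
If $\delta$ is small enough in terms of $\mu$ and $H$, then $f$ is special with probability $O(e^{-cn})$.
\end{lemma}

\begin{proof}
Fix two pairs in $\mc H$ satisfying (a) and (b). We first construct from them a nonzero quadratic form $Q(x,y)$, whose coefficients are polynomials of degree at most $4L$, such that (c) implies
\begin{equation}\label{eq:quad}
Q(f,f^*)\equiv0\pmod{X^K}.
\end{equation}
Let $U$ and $V$ be the $2\times2$ matrices with rows $(\tilde u_i,u_i)$ and $(\tilde v_i,v_i)$, respectively, so that (c) reads $U\binom{f}{f^*}\equiv V\binom{g}{g^*}$. Put $D=\det V$.

If $D=0$, choose a nonzero row vector $\omega$, with entries of degree at most $L$, such that $\omega V=0$. By (b), $\omega U\ne0$, and we take $Q=x\cdot\omega U\binom xy$.

If $D\ne0$, define linear forms by $\binom{\ell_1}{\ell_2}=\adj(V)\,U\binom xy$, and take $Q=\ell_1\ell_2-D^2xy$. Then (c) gives $Q(f,f^*)\equiv D^2(gg^*-ff^*)=0$. Suppose that $Q=0$. Then $\{\ell_1,\ell_2\}=\{\alpha x,\beta y\}$ with $\alpha,\beta\in\Q(X)$ and $\alpha\beta=D^2$. The first row of $V\binom{\ell_1}{\ell_2}=DU\binom xy$ is
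\[
\tilde v_1\ell_1+v_1\ell_2=D(\tilde u_1x+u_1y).
\]
On each side, multiply the coefficient of $x$ by that of $y$. This gives $D^2v_1\tilde v_1=D^2u_1\tilde u_1$, contrary to (a). So $Q\neq0$.

Next we bound the probability of \eqref{eq:quad}. Put $m=\lfloor n/10\rfloor$, so that $K-3m>4L$. If \eqref{eq:quad} holds, then the power series $r=f/f^*$ satisfies $Q(r,1)\equiv0\pmod{X^K}$. Suppose that this congruence had three solutions in $\Q[[X]]$ that are distinct modulo $X^m$. Their Vandermonde determinant would vanish to order less than $3m$ at $0$. By Cramer's rule, the coefficients of $Q$ would be divisible by $X^{K-3m}$, and hence zero, a contradiction. So there are at most two possibilities for $r\bmod X^m$. Given $f^*\bmod X^m$, there are then at most two possibilities for $f\bmod X^m$, and \eqref{eq:quad} has probability at most $2\nu^{m-1}$.

Thus $f$ is special with probability at most $2\nu^{m-1}(\#\mc H)^2$, which is exponentially small if $\delta$ is small enough.
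\end{proof}

From now on we fix $\delta$ as in Lemma~\ref{lem:special}. Note that if $f=AB$ in $\Z[X]$, then $g=A^*B$ is a twin of $f$, with $g^*=AB^*$.

\begin{lemma}\label{lem:three}
Suppose that $f=AB$ is not special. Suppose also that each of $A$ and $B$ has an irreducible factor of degree greater than $L$ that does not divide $f^*$. Put $g=A^*B$. Then there is at most one polynomial $f_1\ne f$ with coefficients in $\Z\cap[-H,H]$ that has the same $K$-ends as $f$ and has a twin with the same $K$-ends as $g$.
\end{lemma}

\begin{proof}
Write such a polynomial and its twin as $f+X^Ku$ and $g+X^Kv$. Then $u\ne0$, and $(u,v)\in\mc H$ by \eqref{eq:twin}. The twin equations give
\begin{equation}\label{eq:expand}
\tilde uf+uf^*-\tilde vg-vg^*=X^K(v\tilde v-u\tilde u).
\end{equation}
If $u\tilde u=v\tilde v$, then multiplying \eqref{eq:expand} by $u$ gives
\[
0=v\tilde vAB+u^2A^*B^*-u\tilde vA^*B-uvAB^*=(uA^*-vA)(uB^*-\tilde vB).
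\]
So $A$ divides $uA^*$ or $B$ divides $uB^*$. Since $f^*=A^*B^*$, the hypothesis then provides a factor of $u$ of degree greater than $L$, which is impossible. Hence $u\tilde u\ne v\tilde v$.

Now suppose that two different polynomials give rise to pairs $(u_1,v_1)$ and $(u_2,v_2)$. We have just verified conditions (a) and (c) of Definition~\ref{def:special}, so (b) must fail. Thus $(\tilde u_2,u_2,\tilde v_2,v_2)=t(\tilde u_1,u_1,\tilde v_1,v_1)$ for some $t\in\Q(X)^\times$. In passing from the first pair to the second, the left side of \eqref{eq:expand} is multiplied by $t$, and the right side, which is nonzero, by $t^2$. So $t=1$ and $u_1=u_2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
If all irreducible factors of $f$ are reciprocal, then $f^*=\pm f$, which is exponentially unlikely by \eqref{eq:palin}. It remains to bound the probability of at least two nonreciprocal irreducible factors.

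Let $\epsilon\in(0,1/10)$ be a constant to be chosen below. Let $\mc B$ be the set of possible values of $f$ that have at least two such factors (with multiplicity), are regular, are not special, and share no nonreciprocal irreducible factor with $f^*$. By Lemmas~\ref{lem:regular} and~\ref{lem:special}, Theorem~\ref{thm:main}(ii) and Smyth's theorem, it suffices to show that $\PP(f\in\mc B)$ is exponentially small.

For each $f\in\mc B$, choose a nonreciprocal irreducible factor $A_f$ of least degree, and let $g_f=A_f^*f/A_f$. Condition on the $K$-ends of $f$, and partition the elements of $\mc B$ with these ends into classes according to the $K$-ends of $g_f$. By Lemma~\ref{lem:ends}, there are at most $\exp(C_1\epsilon\log(1/\epsilon)n)$ classes. Consider one of them.

If a member $f$ has $\deg A_f>L$, then Lemma~\ref{lem:three} applies to $f=A_f\cdot(f/A_f)$. So the class has at most two members, and its conditional probability is at most $2\nu^{L+1}$.

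Otherwise, $\deg A_f\le L$ for all members $f$. The power series $A_f^*/A_f=g_f/f$ is the same modulo $X^K$ throughout the class. So if $A$ and $A_1$ are the chosen factors of two members, then $A^*A_1\equiv AA_1^*\pmod{X^K}$. As $2L<K$, this is an equality. Since $A$ is irreducible and does not divide $A^*$, we get $A_1=\pm A$. Thus all members are divisible by a single nonreciprocal irreducible polynomial, and by Lemma~\ref{lem:middle} the class has conditional probability $O(e^{-c_1L})$.

Summing over the classes and averaging over the ends, we obtain
\[
\PP(f\in\mc B)\ll\exp\bigl(C_1\epsilon\log(1/\epsilon)n-c_2\delta n\bigr),
\]
where $c_2=\min(c_1,\log(1/\nu))$. Now choose $\epsilon$ so that $C_1\epsilon\log(1/\epsilon)\le c_2\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
A noncyclotomic reciprocal irreducible factor $A$ of $f$ divides $f^*$ and has $\log M(A)\ge\lambda_n$. Also $\lambda_n\le\log M(X-2)<1$. By (i) and (ii), $f$ is almost irreducible except with probability $O(e^{-cn}+ne^{-c\lambda_nn})$. By \eqref{eq:dob}, the factor $n$ can be absorbed by decreasing $c$.
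\end{proof}

\section{Proof of Theorems~\ref{thm:short} and~\ref{thm:exp}}\label{sec:final}

Let $f$ be a uniformly random Littlewood polynomial of degree $n$, and let $N=n+1$. Theorem~\ref{thm:main} applies after conditioning on $a_0$ and $a_n$, and its constants are now absolute. Let $\Phi_m$ be the $m$th cyclotomic polynomial. An almost irreducible polynomial is reducible exactly when it has a cyclotomic factor, so
\begin{equation}\label{eq:reduce}
\PP(f\text{ is reducible})=\PP(\Phi_m\mid f\text{ for some }m)+O(e^{-c\lambda_nn}).
\end{equation}

Let $D$ be a monic divisor of $X^m-1$ in $\Z[X]$, of degree $d$. Then
\begin{equation}\label{eq:cyc}
\PP(D\mid f)\le2^{-d},\qquad\text{and}\qquad\PP(D\mid f)\le\Bigl(\frac{2}{\pi\lfloor N/m\rfloor}\Bigr)^{d/2}\quad\text{if }m\le N.
\end{equation}
Indeed, the lowest $d$ coefficients of a multiple of $D$ are determined by the others, which gives the first bound. For the second, apply the same observation to the remainder of $f$ modulo $X^m-1$. Its coefficients are independent sums of at least $\ell=\lfloor N/m\rfloor$ signs, and such a sum takes any given value with probability at most $\sqrt{2/(\pi\ell)}$.

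\begin{proof}[Proof of Theorem~\ref{thm:short} for even $N$]
Each of $\Phi_1$ and $\Phi_2$ divides $f$ with probability
\[
2^{-N}\binom{N}{N/2}=2^{-N}\sum_k\binom{N/2}{k}^2\asymp N^{-1/2}.
\]
By \eqref{eq:cyc}, both divide $f$ with probability $O(1/N)$. Also by \eqref{eq:cyc}, each of the finitely many $m\ge3$ with $\varphi(m)<6$ contributes $O(1/N)$ to \eqref{eq:reduce}, and each other $m$ with $3\le m\le\sqrt N$ contributes $O(N^{-3/2})$. The $m>\sqrt N$ contribute at most $\sum_{m>\sqrt N}2^{-\varphi(m)}\ll1/N$, since $\varphi(m)\ge\sqrt{m/2}$. Now \eqref{eq:asymp} follows from \eqref{eq:reduce} and \eqref{eq:dob}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short} for odd $N$]
Modulo $2$, the polynomial $f$ equals $(X^N-1)/(X-1)$, which is squarefree and does not vanish at $1$. So its cyclotomic factors are among the $\Phi_m(\pm X)$ with $m\mid N$ and $m>1$. If $N$ is prime, these have degree $n$, and the theorem follows from \eqref{eq:reduce}, \eqref{eq:cyc} and \eqref{eq:dob}.

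Let $N$ be composite, and put $\ell=N/p\ge p$. Write $\pi_m=\PP(\Phi_m\mid f)$. Since $f(-X)$ has the same law as $f$, this is also the probability that $\Phi_m(-X)$ divides $f$. The polynomial $\Phi_p$ divides $f$ exactly when the $p$ coefficients of $f\bmod(X^p-1)$ are equal, so
\[
\pi_p=2^{-N}\sum_k\binom{\ell}{k}^p.
\]
There are $\gg\sqrt{\ell/p}$ integers $k$ with $|2k-\ell|\le\sqrt{\ell/p}$. For each of them, Stirling's formula gives $2^{-\ell}\binom\ell k=\sqrt{2/(\pi\ell)}\,e^{O(1/p)}$. With $G(x)=(2x/(\pi N))^{(x-1)/2}$, we deduce that
\begin{equation}\label{eq:lower}
\pi_p\gg p^{-1/2}G(p)\gg N^{-(p-1)/2}\ge N^{-\sqrt N/2}.
\end{equation}

We claim that $\pi_m\ll N^{-1/5}\pi_p$ for every divisor $m>p$ of $N$. We use \eqref{eq:cyc} and \eqref{eq:lower} in three cases.
\begin{itemize}
\item If $m>N^{3/5}$, then $\pi_m\le2^{-\varphi(m)}$ and $\varphi(m)\gg N^{0.55}$, which suffices.
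\item If $m\le N^{3/5}$ is composite, then $\varphi(m)\ge p(p-1)\ge3(p-1)$, so
\[
\pi_m\le N^{-\varphi(m)/5}\le N^{-3(p-1)/5}\ll N^{-1/5}\pi_p.
\]
\item If $m\le N^{3/5}$ is prime, then, as $G$ is decreasing on $[1,N^{3/5}]$,
\[
\pi_m\le G(m)\le G(p+2)\ll(p/N)G(p)\ll p^{3/2}N^{-1}\pi_p\le N^{-1/4}\pi_p.
\]
\end{itemize}
Since $N$ has $N^{o(1)}$ divisors, these $m$ contribute $O(N^{-1/6}\pi_p)$ in total.

Finally, $\lfloor N/(2p)\rfloor\ge\ell/3$ and $\ell\ge\sqrt N$, so
\[
\PP(\Phi_p\Phi_{2p}\mid f)\le(2/\ell)^{p-1}\ll p^{1/2}(2\pi/\ell)^{(p-1)/2}\pi_p\ll N^{-1/2}\pi_p.
\]
The error term in \eqref{eq:reduce} is negligible by \eqref{eq:dob} and \eqref{eq:lower}. Hence $f$ is reducible with probability $(2+O(N^{-1/6}))\pi_p$, which is \eqref{eq:asymp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}(ii)]
By Theorem~\ref{thm:main}(i) and (ii), it suffices to bound $\log M(A)$ from below for the noncyclotomic irreducible factors $A$ of $f$. We use a congruence argument of the kind introduced by Borwein, Dobrowolski and Mossinghoff \cite{BDM}.

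Take $A$ monic, of degree $d$, with a root $\alpha$. Modulo $2$, it divides $(X^N-1)/(X-1)$. Let $m$ be the least power of $p$ such that $A$ divides $X^m-1$ modulo $2$. Then $\alpha^m\in1+2\Z[\alpha]$, so $\alpha^{2m}-1$ is a nonzero element of $4\Z[\alpha]$. Taking norms gives $4^d\le2^dM(A)^{2m}$, that is,
\[
\log M(A)\ge\frac{d\log2}{2m}.
\]
If $p=2$, then $A\equiv(X-1)^d\pmod2$, so $m<2d$. If $p$ is odd, then $A\bmod2$ is squarefree and therefore has a root of multiplicative order $m$. So $d$ is at least the order of $2$ in $(\Z/m\Z)^\times$. This order is at least $m/p^e$, where $p^e$ is the exact power of $p$ dividing $2^{p-1}-1$. If $2$ generates $(\Z/p^2\Z)^\times$, the order is $\varphi(m)\ge m/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}(i)]
If Lehmer's conjecture is true, then $\lambda_n\gg1$, and there is nothing to prove. For completeness we give the converse, which is the observation from \cite{BV} mentioned in the introduction.

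Take $H=1$, $\mu(0)=1/2$ and $\mu(\pm1)=1/4$. Suppose that, in each degree $m$, the polynomial of Theorem~\ref{thm:main} fails to be almost irreducible with probability $O(e^{-cm})$. We may assume that $c\le\log2$. Let $A$ be irreducible of degree $d$, with $1<M(A)\le1.3$. Then $A$ is monic up to sign, and it is reciprocal by Smyth's theorem. So no multiple of $A$ is almost irreducible.

Let $\alpha$ be a root of $A$. The values at $\alpha$ of the $0,1$-polynomials of degree at most $n$ lie in the lattice $\Z[\alpha]\subset\Q(\alpha)\otimes\R$. Under the embedding $\alpha\mapsto\alpha'$, they are bounded by $(n+1)\max(1,|\alpha'|)^n$. So there are $O_A(n^dM(A)^n)$ such values. Let $h$ be the difference of two independent uniform $0,1$-polynomials of degree at most $n$. By the Cauchy--Schwarz inequality,
\[
\PP(A\mid h)\gg_An^{-d}M(A)^{-n}.
\]
On the other hand, the coefficients of $h$ are independent with law $\mu$. The probability that its first and last nonzero coefficients are in positions $i$ and $i+m$ is at most $2^{m-n}$. Given these positions and these two coefficients, $X^{-i}h$ is a polynomial of degree $m$ as in Theorem~\ref{thm:main}. Therefore
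\[
\PP(A\mid h)\ll2^{-n}+n\sum_{m=1}^n2^{m-n}e^{-cm}\ll n^2e^{-cn}.
\]
Letting $n\to\infty$ gives $\log M(A)\ge c$. By Kronecker's theorem, this is Lehmer's conjecture.
\end{proof}

\end{document}
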